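\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}\numberwithin{theorem}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\title[Fluctuations of the inhomogeneous ASEP]{KPZ fluctuations of the colored ASEP with smoothly varying rates}
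\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the scaling limit of the colored (or multi-species) ASEP whose rates are an arbitrary smooth function of macroscopic space and time. Along every nondegenerate optimal characteristic, and for every asymmetry $q\in[0,1)$, the colored height function fluctuates on the scale $N^{1/3}$ and converges to the directed landscape placed in an explicit quadratic potential. When the potential is confining, the one-point limit is not a Tracy--Widom law. The proof uses the Yang--Baxter equation to carry a perturbation of the rates to the final time, where equilibrium estimates control it.
\end{abstract}

\maketitle

\section{Introduction}

Johansson \cite{J} proved that the current of the TASEP with the step initial condition has fluctuations of order $t^{1/3}$, governed by the GUE Tracy--Widom law. Tracy--Widom \cite{TW} extended this to the ASEP. Aggarwal--Corwin--Hegde \cite{ACH1,ACH2} then showed that the whole colored ASEP converges to the directed landscape of Dauvergne--Ortmann--Vir\'ag \cite{DOV}. These theorems rest on exact solvability, and they require all bonds to have the same rate.

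The color-position symmetry of Borodin--Bufetov \cite{BB} has no such restriction: it holds for rates that depend arbitrarily on space and time. For smoothly varying rates, however, the asymptotic input available to it has been the hydrodynamic limit, cf.\ \cite{CR,Ba}, and \cite{BGS} for a recent extension. Fluctuations in inhomogeneous space are known for specially designed integrable systems \cite{BP,KPS}, where the Tracy--Widom law survives. For the ASEP, or even the TASEP, with generic smooth rates, we know of no earlier proof of the exponent $1/3$. In this paper we find the full scaling limit.

Let us define the process. Fix $q\in[0,1)$ and a smooth function $r:\R^2\to(0,\infty)$ that is bounded, bounded away from zero, and has bounded derivatives. Each site of $\Z$ holds one particle with an integer color. At time $t$, the particles at $z$ and $z+1$ swap at rate $Nr(z/N,t)/(1-q)$ if the left one has the lower color, and at $q$ times this rate otherwise. Using the same clocks for all $s$, start at time $s$ from the \emph{packed} configuration, in which site $z$ has color $z$, and set
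\[
S(y,s;z,t)=y-z-2\,\#\{\text{particles of color $\le y$ at positions $>z$ at time $t$}\}.
\]
For fixed $(y,s)$ this is the height function of the one-color ASEP with the step initial condition at $y$.

To leading order, $S/N$ is the maximum over Lipschitz paths $\zeta$ of the action
\[
\cA(\zeta)=\int r\,g(\zeta'/r)\,dt,\qquad r=r(\zeta(t),t),\qquad g(u)=\min_{|m|\le1}\Bigl(um-\frac{1-m^2}2\Bigr).
\]
A \emph{characteristic} is a solution $(\xi(t),m(t))$, $0\le t\le T$, $|m|<1$, of the Euler--Lagrange equations
\[
\xi'=-rm,\qquad m'=-\tfrac12r_x(1-m^2).
\]
Here $(1+m)/2$ is the density of particles. Along a characteristic define an intrinsic time and a curvature,
\begin{equation}\label{eq:taukappa}
\tau(t)=\frac12\int_0^tr\,(1-m^2)^2\,ds,\qquad \kappa=\frac{2\,r_{xx}}{r\,(1-m^2)^3},
\end{equation}
and regard $\kappa$ as a function of $\tau$. A direct computation shows that, for $\gamma$ vanishing at both ends, the variation $\xi+2\eps\gamma/(1-m^2)$ changes the action by
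\[
-\eps^2\int\bigl((d\gamma/d\tau)^2+\kappa\gamma^2\bigr)\,d\tau+O(\eps^3).
\]
We call the characteristic \emph{regular} if this quadratic form is negative definite and $\xi$ is the only maximizer of $\cA$ with its endpoints.

Give the site $z$ at time $t$ the coordinate $X=\frac12N^{-2/3}(1-m(t)^2)(z-N\xi(t))$, and put $H(x,t)=\cA(\xi|_{[0,t]})+m(t)(x-\xi(t))$. If $(y,s)$ and $(z,t)$ have coordinates $X$ and $Y$ (up to rounding), set
\[
\hat S(X,s;Y,t)=N^{-1/3}\bigl(S(y,s;z,t)-NH(z/N,t)+NH(y/N,s)\bigr).
\]
Finally, let $\cL$ be the directed landscape, and let $\|\gamma\|_\cL$ be the length of a continuous path $\gamma$ in it. The \emph{landscape in a quadratic potential} is
\[
\cL^\kappa(X,u;Y,u')=\sup_{\gamma(u)=X,\ \gamma(u')=Y}\Bigl(\|\gamma\|_\cL-\int_u^{u'}\kappa(\tau)\gamma(\tau)^2\,d\tau\Bigr).
\]
Our main result is the following.

\smallskip
\noindent\textbf{Landscape Theorem.} \emph{Along any regular characteristic, for $0\le s<t\le T$,
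\[
\hat S(X,s;Y,t)\ \longrightarrow\ \cL^\kappa(X,\tau(s);Y,\tau(t)),\qquad N\to\infty,
\]
in distribution, locally uniformly in $(X,Y)$ and jointly for finitely many pairs $(s,t)$. The limit is finite and continuous in $(X,Y)$.}
\smallskip

Thus the gradient of the rate only bends the characteristic and changes the coordinates, while its second derivative changes the limiting object. For constant $r$ this is the theorem of \cite{ACH1}. The homogeneous case, in the form of \cite{ACH2}, is an input to our proof. Quadratic potentials were studied for the KPZ equation in the physics literature by Barraquand--Le Doussal--Rosso \cite{BLR}, in connection with time-dependent noise.

\subsection*{The current through a bottleneck}
Let $r=r(x)$ have a strict global minimum at $0$, with $r''(0)>0$. For the step initial condition, the current through the origin up to time $T$ is
\[
\tfrac14r(0)TN-\tfrac12N^{1/3}\,\cL^\kappa\bigl(0,0;0,\tfrac12r(0)T\bigr)+o(N^{1/3}),\qquad \kappa=2r''(0)/r(0),
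\]
in distribution. No shift and rescaling turns this limit into the GUE Tracy--Widom law, see Corollary \ref{cor:notTW}.

\subsection*{Second class particle in a dissolving shock}
Borodin--Bufetov \cite[Theorem 6.3]{BB} located the second class particle in a dissolving GUE-GUE shock of the homogeneous TASEP. Example \ref{ex:second} gives the counterpart for doubly inhomogeneous rates.

\subsection*{The method}
The main difficulty is the gradient of $r$. It changes the density along the characteristic by a quantity of order one, so it is not a small perturbation. We first treat rates that are affine in space, and deform them continuously into constant rates. The derivative along the deformation inserts a generator at every intermediate time. The Yang--Baxter equation lets us carry all these insertions to the final time, where they act on an explicit test function. The result is a fluctuation field whose time average is small. The remaining, quadratic part of $r$ is added by monotone couplings.

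Several ingredients are adapted from earlier work. The commutation relation goes back to Sutherland \cite{Su} and to the boost operator of Tetel'man \cite{Te}. The multiscale replacement is that of Gon\c calves--Jara \cite{GJ}. Lemma \ref{lem:exp} is a version of the identity of Rains \cite{Ra}, used for tail bounds in \cite{EJS,LS}. We use the characterization of the landscape by Dauvergne--Zhang \cite{DZ}, and an exchange argument in the spirit of theirs.

\smallskip
Section \ref{sec:prelim} collects couplings and quoted results. Sections \ref{sec:affine} and \ref{sec:conv} deal with affine rates. Section \ref{sec:smooth} proves the Landscape Theorem, and Section \ref{sec:appl} contains the applications.

\section{Height functions and the directed landscape}\label{sec:prelim}

\subsection{Preliminaries}

A \emph{height function} is a map $h:\Z\to\Z$ with spins $\sigma_z=h(z)-h(z-1)\in\{\pm1\}$; a spin $+1$ is a particle. Fix $q_0\in(q,1)$. A \emph{model} is a pair of bounded functions $r^\downarrow,r^\uparrow$ of $(z,t)$ with $0\le r^\uparrow\le q_0r^\downarrow$. At rate $Nr^\downarrow$ the value $h(z)$ is replaced by $\max(h(z-1),h(z+1))-1$. At rate $Nr^\uparrow$ it is replaced by $\min(h(z-1),h(z+1))+1$. We write $S(y,s;\cdot,t)$ for the evolution of the wedge $-|\cdot-y|$ from time $s$. The process of the introduction has $r^\downarrow=r/(1-q)$ and $r^\uparrow=qr^\downarrow$.

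All models are obtained by thinning the same Poisson processes. We say that model 1 is \emph{below} model 2 in a region if $r_1^\downarrow\ge r_2^\downarrow$ and $r_1^\uparrow\le r_2^\uparrow$ there. Additive constants in height functions are always rounded so that parities agree. We write $\eps_N$ for any quantity that decays faster than every power of $N$, and call events of probability $\eps_N$ \emph{negligible}. Constants $c,C$ may change from line to line. The first three of the following facts are standard.

\begin{enumerate}
\item[(P1)] Let model 1 be below model 2 between two space-time curves. If $h_1\le h_2$ at the initial time and along both curves, then $h_1\le h_2$ between them. On all of $\Z$ no boundary condition is needed.
\item[(P2)] If $h_2-h_1$ is nondecreasing, it stays so when both evolve in the same model.
\item[(P3)] There is a constant $V$ such that influence travels a distance $d\ge VNt$ in time $t$ with probability at most $Ce^{-cd}$.
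\item[(P4)] (Color-position symmetry, \cite[Theorem 3.1]{BB}.) If $r^\uparrow/r^\downarrow$ is constant, then $(y,z)\mapsto S(y,s;z,t)$ has the same law as $(y,z)\mapsto S^{\rm rev}(z,s;y,t)$, where $S^{\rm rev}$ uses the rates reversed in time on $[s,t]$.
\end{enumerate}

The next lemma says that every model is nearly a last passage model. Its use of the blocking measure follows \cite{BS}, cf.\ also \cite{QS,ACH1}.

\begin{lemma}\label{lem:var}
One always has $h(z,t)\ge h(y,s)+S(y,s;z,t)$. If $h(\cdot,s)$ is independent of the later clocks, then outside a negligible event
\[
h(z,t)\le\max_{|y-z|\le VN(t-s)+\sqrt N}\bigl(h(y,s)+S(y,s;z,t)\bigr)+\log^2N .
\]
\end{lemma}

\begin{proof}
The first claim is (P1). For an interval $I$, let $h_I$ be the evolution of $\max_{y\in I}(h(y,s)-|\cdot-y|)$. By (P3) we may replace $h$ by $h_I$, where $I$ is the range of $y$ in the statement.

Cut $I$ into a left half $I_1$ and a right half $I_2$. Initially $h_I=\max(h_{I_1},h_{I_2})$ and $h_{I_2}-h_{I_1}$ is nondecreasing. So the particle configurations satisfy $\eta_{I_1}\le\eta_I\le\eta_{I_2}$, and they differ at finitely many sites. Call the particles of $\eta_I-\eta_{I_1}$ second class and those of $\eta_{I_2}-\eta_I$ third class. Let $W$ count the pairs with a second class particle to the left of a third class one. Initially $W=0$. At any time
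\[
h_I(z)-\max(h_{I_1}(z),h_{I_2}(z))=2\min\bigl(\#\{\text{second class}\le z\},\#\{\text{third class}>z\}\bigr)\le2\sqrt W .
\]

Condition on the trajectory of $(\eta_{I_1},\eta_{I_2})$. The word formed by the two classes then evolves as an exclusion process with time-dependent bond rates, and each left rate is at most $q_0$ times the right rate. By monotonicity it is dominated by the measure proportional to $q_0^W$, which is reversible when the ratio equals $q_0$. Hence $\Prob(W\ge n)\le\sum_{k\ge n}p(k)q_0^k$, where $p$ is the partition function. So $2\sqrt W\le(\log N)^{2/3}$ outside a negligible event.

Repeat the halving until the intervals are single points. Errors add only along a branch of the resulting tree, whose depth is $O(\log N)$.
\end{proof}

\subsection{Known results}

Write $\cL_{s,t}(X,Y)=\cL(X,s;Y,t)$ and $(f\diamond M)(Y)=\sup_X(f(X)+M(X,Y))$. The same symbol denotes the composition of two kernels. From \cite{DOV} we use that $\cL$ has independent increments, that $\cL_{s,t}\diamond\cL_{t,u}=\cL_{s,u}$, and that geodesics exist. By definition $\|\gamma\|_\cL$ is the infimum, over partitions, of the sum of $\cL$ along $\gamma$. By \cite[Corollary 10.7]{DOV}, for bounded times
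\begin{equation}\label{eq:shape}
\Bigl|\cL_{s,t}(X,Y)+\frac{(X-Y)^2}{t-s}\Bigr|\le \mathfrak C\log^2(2+|X|+|Y|),
\end{equation}
where the random constant $\mathfrak C$ has all moments. By \cite[Proposition 10.5]{DOV}, for $|X|,|Y|\le b$ and $t-s$ bounded below, $\cL$ is $\frac14$-H\"older in time, with a constant whose moments grow polynomially in $b$.

For a height function at time $t$ put $\hat h(X,t)=N^{-1/3}(h(z)-NH(z/N,t))$, where $z$ has coordinate $X$. Let $\fB$ be a two-sided Brownian motion of variance $2$, independent of $\cL$.

\begin{theorem}[\cite{ACH2}]\label{th:ACH}
Let $r$ be constant and $q\in[0,1)$ fixed. Start from independent spins of mean $m\in(-1,1)$, with $\hat h(0,0)=0$. Then $(\hat h(\cdot,0),\hat h(\cdot,t))\to(\fB,\fB\diamond\cL_{0,\tau(t)})$ in distribution, locally uniformly.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2 and the remark after it]{DZ}}]\label{th:DZ}
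Let $M_{s,t}$ be random continuous functions on $\R^2$, indexed by $s<t$ in a countable dense subset of an open interval. Suppose that they are independent over non-overlapping time intervals, and that $M_{s,t}\diamond M_{t,u}\le M_{s,u}$. Suppose also that $f\diamond M_{s,t}$ has the law of $f\diamond\cL_{s,t}$ whenever $f$ is finite on a nonempty finite set and $-\infty$ elsewhere. Then $M$ is the restriction of a directed landscape.
\end{theorem}

\section{Affine rates: product measures and locality}\label{sec:affine}

Until Section \ref{sec:long} we work on a short time block. After a translation it is $[0,\delta]$, and $\xi(0)=0$. An \emph{affine model} has $r^\downarrow=\varrho/(1-q')$ and $r^\uparrow=q'r^\downarrow$, where $q'\le q_0$ and
\[
\varrho(x,t)=\alpha(t)+\beta(t)x\qquad\text{for }|x|\le w,\quad x=z/N .
\]
Outside this window $\varrho$ is continued as a constant on each side. The main example is the \emph{tangent model}, with $q'=q$ and $\varrho=r(\xi(t),t)+r_x(\xi(t),t)(x-\xi(t))$. It shares the characteristic $(\xi,m)$ with $r$.

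Along a characteristic of an affine model, $\theta=\operatorname{artanh}m$ satisfies $\theta'=-\beta/2$. For every $k$ the function
\[
H_k(x,t)=x\tanh(\theta(t)+k)-\frac12\int_0^t\frac{\alpha(s)\,ds}{\cosh^2(\theta(s)+k)}
\]
solves $\partial_tH_k=-\frac12\varrho\,(1-(\partial_xH_k)^2)$. Differentiation along $\xi$ shows that $H_0=H$ and that, at $k=0$,
\begin{equation}\label{eq:Hk}
\partial_kH_k(x,t)=(1-m(t)^2)(x-\xi(t)),\qquad \partial_k^2H_k(\xi(t),t)=2\tau(t).
\end{equation}
Every curve $X=\mathrm{const}$ is again a characteristic, with the same $\theta$.

All estimates below are uniform over families in which $\alpha,\beta,\theta$ are bounded and $\varrho$ is bounded below. We fix $w$ small, and then $\delta$ so small that characteristics and influence move by at most $w/10$. We only ever look at sites with $|z|\le wN/2$.

\subsection{An exponential identity}

Let $L=\lfloor wN\rfloor$. The \emph{open chain} with parameters $k_\pm$ has heights $h(z)$, $|z|\le L$. The end values $h(\pm L)$ are updated by the usual rule, using a fresh outside spin of mean $m_\pm=\tanh(\theta(t)+k_\pm)$. By (P3), the open chain agrees with the process on $\Z$ at the sites we look at, outside an event of probability $e^{-cN}$.

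\begin{lemma}\label{lem:exp}
Start the open chain at time $s$ from independent spins, with mean $\tanh(\theta(s)+k_-)$ at sites $\le y$ and mean $\tanh(\theta(s)+k_+)$ at sites $>y$. Then
\[
\E\,e^{(k_--k_+)(h(z,t)-h(y,s))}=\exp\Bigl(N\int_{k_+}^{k_-}\bigl[H_k(z/N,t)-H_k(y/N,s)\bigr]dk\Bigr).
\]
If $k_-=k_+=k$, the spins at time $t$ are independent with mean $\tanh(\theta(t)+k)$, and $\E[h(z,t)-h(y,s)]=N[H_k(z/N,t)-H_k(y/N,s)]$.
\end{lemma}

\begin{proof}
Put $\theta_\pm=\theta+k_\pm$ and $\varrho_z=\varrho(z/N,t)$. The forward operator multiplies the weight $\exp(\theta_+h(L)-\theta_-h(-L))$ by
\begin{multline*}
\frac N2\Bigl[\varrho_{-L}(\sigma_{-L+1}-m_-)+\sum_{|z|<L}\varrho_z(\sigma_{z+1}-\sigma_z)+\varrho_L(m_+-\sigma_L)\Bigr]\\
=-\frac\beta2\bigl(h(L)-h(-L)\bigr)+\frac N2(\varrho_Lm_+-\varrho_{-L}m_-).
\end{multline*}
Since $\theta_\pm'=-\beta/2$, this weight times $\exp\bigl(\frac N2\int(\varrho_Lm_+-\varrho_{-L}m_-)\bigr)$ solves the forward equation.

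Multiply this solution by $e^{(k_--k_+)h(z)}$. The product is invariant under vertical shifts, and we sum it over the spins. At time $s$ we get the normalizing constant of the initial law times the required expectation. At time $t$ we get an explicit product of powers of $2\cosh\theta_\pm(t)$. The terms proportional to $L$ cancel because $(\log\cosh\theta_\pm)'=-\beta m_\pm/2$, and what remains is the stated formula.

For $k_-=k_+$ the same solution gives the law of the spins. The mean follows from $\partial_t\E h(z,t)=-\frac N2\varrho_z(1-m_\pm^2)$.
\end{proof}

\begin{lemma}\label{lem:tail}
Start an affine model at time $s$ from independent spins of mean $m(s)$, with $\hat h(0,s)=0$. For $a,u\ge1$,
\[
\Prob\Bigl(\sup_{|X|\le a,\ s\le t\le\delta}|\hat h(X,t)|>u\sqrt a\Bigr)\le Cae^{-cu}+\eps_N .
\]
Moreover, $\hat h$ is asymptotically equicontinuous in $(X,t)$ on compact sets, in probability.
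\end{lemma}

\begin{proof}
Take $t<t'$ with $t'-t\ge N^{-3/4}$, and sites $y,z$. Put
\[
\nu=2N(\tau(t')-\tau(t)),\qquad d=N\partial_k\bigl[H_k(z/N,t')-H_k(y/N,t)\bigr]_{k=0}.
\]
Let $D$ be $h(z,t')-h(y,t)$ minus its mean for $k=0$. Write $D^{k_-,k_+}$ for the same quantity under the data of Lemma \ref{lem:exp} at time $t$, coupled so that equal parameters give equal spins. Let $1\le u\le\log^2N$ and define $k>0$ by $k^3\nu=u^{3/2}$; then $k\le CN^{-1/12}\log N$. For $k_\pm=O(k)$ and $d=O(k\nu)$, Taylor expansion gives, in the open chain,
\begin{equation}\label{eq:mgf}
\E\exp\bigl((k_--k_+)D^{k_-,k_+}\bigr)=\exp\Bigl(\int_{k_+}^{k_-}\bigl(jd+\tfrac12j^2\nu\bigr)dj+o(1)\Bigr).
\end{equation}

\emph{Upper tail.} Choose $z$ with $d=O(1)$. Split the maximum in Lemma \ref{lem:var} at $y$ to get $D\le\max(D^{k,0},D^{0,-k})+\log^2N$. By \eqref{eq:mgf}, $\Prob(D>k^2\nu)\le Ce^{-5k^3\nu/6}+\eps_N$.

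\emph{Lower tail.} Choose $z$ with $d=3k\nu+O(1)$. Lemma \ref{lem:var} gives $D^{-k,0}\le\max(D,D^{-k,-3k})+\log^2N$. By \eqref{eq:mgf},
\[
\E e^{-kD^{-k,0}}\le Ce^{4k^3\nu/3},\qquad \E e^{2kD^{-k,-3k}}\le Ce^{-23k^3\nu/3}.
\]
Hence $\Prob(D<-2k^2\nu)\le Ce^{-2k^3\nu/3}+\eps_N$. Moving $z$ back to $d=O(1)$ crosses $O(k\nu)$ independent spins. This changes $D$ by more than $k^2\nu$ with probability at most $2e^{-ck^3\nu}+\eps_N$.

Since $k^2\nu=u\nu^{1/3}$, we have shown that
\[
\Prob\bigl(|\hat h(X,t')-\hat h(X,t)|>u(t'-t)^{1/3}\bigr)\le Ce^{-cu}+\eps_N,
\]
and this extends to all $u$ by monotonicity. Spatial increments obey Hoeffding's inequality. Over times shorter than $N^{-3/4}$, counting clock rings shows that $\hat h$ changes by at most $N^{-1/12}\log^2N$ outside a negligible event. Dyadic chaining now gives equicontinuity, and an exponential tail for the oscillation on each box $[X,X+1]\times[s,\delta]$. A union bound over these boxes and the maximal inequality for the initial walk finish the proof.
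\end{proof}

We say that Bernoulli data have \emph{tilt} $\mu$ if the spins have mean $\tanh(\theta(s)+\mu N^{-1/3}/2)$ and $\hat h(0,s)=0$. For fixed $\mu$, \eqref{eq:Hk} gives
\begin{equation}\label{eq:mean}
\E\hat h(X,t)=\mu X+\tfrac14\mu^2(\tau(t)-\tau(s))+O\bigl((1+|X|)N^{-1/3}\bigr).
\end{equation}
Lemma \ref{lem:tail}, applied along the tilted characteristic, bounds the fluctuations around this mean.

\subsection{Locality}

\begin{lemma}\label{lem:loc}
There is $c_0>0$ with the following property. Let $a,\mu,K>0$ and $s<t$ satisfy
\[
\mu a\ge1,\qquad(\mu^2+K)(t-s)\le c_0\mu a,\qquad\max(a,\mu,\sqrt K)\le c_0N^{1/3}.
\]
Suppose that the rates of models 1 and 2 are everywhere within a factor $1\pm KN^{-2/3}$ of those of a given affine model. Suppose also that model 1 is below model 2 in the box $\{|X|\le a\}\times[s,t]$. Then, outside an event of probability $C(1+a)e^{-c\mu a/\sqrt{1+a}}+\eps_N$, for all $|X|,|Y|\le a/10$,
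\[
\hat S^1(X,s;Y,t)\le\mu a,\qquad \hat S^1(X,s;Y,t)\le\max\bigl(\hat S^2(X,s;Y,t),-\mu a/2\bigr)+N^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $f^\pm$ be Bernoulli data of tilt $\pm\mu$ at time $s$. Multiply the down rates of the affine model by $1\pm KN^{-2/3}$ and its up rates by $1\mp KN^{-2/3}$. This gives two affine models that enclose models 1 and 2. In both of them, the evolution of $f^\pm$ has mean
\[
\pm\mu X+O\bigl((\mu^2+K)(t-s)+\mu^2aN^{-1/3}+N^{-1/3}\bigr)
\]
in the box, and its characteristic from $X=0$ stays at distance $O(a)$ from $X=0$. For small $c_0$, Lemma \ref{lem:tail} and (P1) show the following, outside an event of the stated probability. The evolutions $h^\pm$ of $f^\pm$ in models 1 and 2 satisfy
\[
|\hat h^\pm(Y,u)\mp\mu Y|\le\mu a/10\qquad\text{on the box and its lateral boundary.}
\]

Fix $|X|\le a/10$. The first part of Lemma \ref{lem:var} gives $\hat S^1(X,s;Y,u)\le-\mu|Y-X|+\mu a/5$. This proves the first claim, and shows that $\hat S^1\le-0.7\mu a$ on the lateral boundary.

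Let $h$ evolve in model 2 from the maximum of three functions: the wedge at $X$ with rescaled height $0$, and $f^\pm$ lowered by $\mu a$ in rescaled units. On the lateral boundary $\hat h\ge-0.1\mu a$. By (P1), $\hat S^1(X,s;\cdot,\cdot)\le\hat h$ in the box. By Lemma \ref{lem:var},
\[
\hat h(Y,t)\le\max\bigl(\hat S^2(X,s;Y,t),\ \hat h^+(Y,t)-\mu a,\ \hat h^-(Y,t)-\mu a\bigr)+N^{-1/4}.
\]
For $|Y|\le a/10$ the last two entries are at most $-0.8\mu a$.
\end{proof}

\section{Affine rates: convergence to the landscape}\label{sec:conv}

\subsection{Carrying a perturbation to the final time}

Let $\ell_z$ be the generator of the moves at $z$, with down rate $1/(1-q')$ and up rate $q'/(1-q')$. Put $\mathsf L=\sum_{|z|<L}\ell_z$ and $\mathsf B=\sum_{|z|<L}z\ell_z$. The generator $\cG$ of the open chain is $N\alpha\mathsf L+\beta\mathsf B$ plus the two boundary terms. Let $U_{s,t}F(h)=\E[F(h(\cdot,t))\mid h(\cdot,s)=h]$. Now let $\alpha,\beta,\theta$ depend smoothly on a parameter $\la\in[0,1]$, and write a dot for $\partial_\la$. Operator norms refer to the supremum norm.

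\begin{proposition}\label{prop:YB}
For small $\delta$ there are operators
\[
\cQ(t)=\varkappa(t)\mathsf B+N\cP(t),\qquad \cP=\sum_{-L<z\le z+n<L}\cP_{z,n},\qquad |\varkappa|\le C,\quad\|\cP_{z,n}\|\le C2^{-n},
\]
with the following properties. Each $\cP_{z,n}$ is a polynomial without constant term in $\ell_z,\dots,\ell_{z+n}$, whose coefficients do not depend on $z$, $L$ or the boundary parameters. If $|F|\le1$ and $F$ depends only on the heights in $|z|\le L/4$, then
\begin{equation}\label{eq:carry}
(\partial_\la U_{0,t})F=U_{0,t}\,\cQ(t)F+O(e^{-cN}).
\end{equation}
The same holds for $F(h)=h(z)$, $|z|\le L/4$.
\end{proposition}

\begin{proof}
The operators $E_z=(1-q')\ell_z$ commute at distance at least two, and satisfy
\[
E_z^2=-(1+q')E_z,\qquad E_zE_{z\pm1}E_z=q'E_z .
\]
For a small complex $p$, let $b=b(p)$ solve $(1-q')b'=(1-b)(1-q'b)$ with $b(0)=0$, and put $W_z=1+bE_z$. These are the asymmetric swaps of \cite{BB}. In this proof a prime on $b$, $W$, $\mathsf T$ or $A$ denotes $\partial_p$. We have
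\begin{equation}\label{eq:suth}
W_zW_{z+1}\ell_z-\ell_{z+1}W_zW_{z+1}=W_z'W_{z+1}-W_zW_{z+1}',
\end{equation}
because both sides equal $b'(E_z-E_{z+1})$. This is the infinitesimal Yang--Baxter equation.

Let $\mathsf T=W_{-L+1}\cdots W_{L-1}$, and put
\[
A_z=(W_{z+1}\cdots W_{L-1})^{-1}\,W_z^{-1}W_z'\,(W_{z+1}\cdots W_{L-1}),\qquad A=\sum_{|z|<L}A_z=\mathsf T^{-1}\mathsf T'.
\]
Note that $A(0)=\mathsf L$. Perform the conjugations in $A_z$ one at a time. This gives $A_z=\sum_nA_{z,n}$, with $A_{z,0}=W_z^{-1}W_z'$ and $A_{z,n}=W_{z+n}^{-1}[A_{z,n-1},W_{z+n}]$, since $W_{z+n}$ commutes with all earlier terms. So $\|A_{z,n}\|\le C2^{-n}$ for small $|p|$. By Cauchy's estimates the same holds for the derivatives in $p$.

Multiplying \eqref{eq:suth} by the other factors of $\mathsf T$ gives, for $-L<z<L-1$,
\[
\mathsf T^{-1}\ell_{z+1}\mathsf T=\ell_z-A_z+A_{z+1}.
\]
The $p$-derivative of the left side is its commutator with $A$. Therefore
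\[
[\ell_z,A]=\mathsf J_{z+1}-\mathsf J_z,\qquad \mathsf J_z:=A_z'-[A_z,A],\qquad\sum_z\mathsf J_z=A'.
\]

Call an operator \emph{remote} if its norm is polynomial in $N$, and its restriction to functions of the heights in $|z|\le L/2$ has norm at most $e^{-cN}$. Write $\equiv$ for equality up to remote operators. By the decay of $A_{z,n}$, the operators $\mathsf J_{\pm(L-1)}$ and $[\ell_{L-1},A]$ are remote. So are the commutators of $A$ and $\mathsf B$ with the boundary generators. Summation by parts gives
\[
[\mathsf L,A]\equiv0,\qquad[\mathsf B,A]\equiv-A',\qquad[\cG,A]\equiv-\beta A',
\]
and these relations may be differentiated in $p$. In particular $[\mathsf L,\mathsf B]\equiv A'(0)$. Now define
\[
\varkappa(t)=\int_0^t\dot\beta,\qquad p_{u,t}=\int_u^t\beta,\qquad \cP(t)=\int_0^t\bigl[\dot\alpha(u)A(p_{u,t})-\alpha(u)\varkappa(u)A'(p_{u,t})\bigr]du .
\]
Then $\partial_t\cP+[\cG,\cP]\equiv\dot\alpha\mathsf L-\alpha\varkappa A'(0)$. It follows that $\mathcal R:=\dot\cG-\partial_t\cQ-[\cG,\cQ]$ is remote. Since $\partial_tU_{0,t}=U_{0,t}\cG$ and $\cQ(0)=0$,
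\[
\partial_\la U_{0,t}-U_{0,t}\cQ(t)=\int_0^tU_{0,u}\,\mathcal R(u)\,U_{u,t}\,du .
\]
By (P3), $U_{u,t}F$ is within $e^{-cN}$ of a function of the heights in $|z|\le L/2$. This proves \eqref{eq:carry}. For $F=h(z)$ the argument is the same, because $U_{u,t}F-F$ is bounded by $CN$.
\end{proof}

\subsection{Bernoulli initial data}

A deterministic time change does not affect the Landscape Theorem. From now on we assume that $\tau(t)=t$, that is, $r=2/(1-m^2)^2$ along $\xi$. Put $\omega(t)=1/(1-m(t)^2)$.

For $\mathbf c=(c^\downarrow,c^\uparrow)\in\mathbb Q^2$, let \emph{model $\mathbf c$} be the tangent model with down rates multiplied by $1+c^\downarrow N^{-2/3}$ and up rates multiplied by $1+c^\uparrow N^{-2/3}$. Hats still refer to the tangent model. Put
\[
\bar c=\frac{c^\downarrow-qc^\uparrow}{1-q},\qquad\Delta_{\mathbf c}(s,t)=\bar c\int_s^t\omega .
\]

\begin{proposition}\label{prop:bern}
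Start model $\mathbf c$ at time $s$ from Bernoulli data of tilt $0$. Then $(\hat h(\cdot,s),\hat h(\cdot,t))\to(\fB,\fB\diamond\cL_{s,t}-\Delta_{\mathbf c}(s,t))$ in distribution, locally uniformly.
\end{proposition}

\begin{proof}
Model $\mathbf c$ is affine, with $q'=q+O(N^{-2/3})$ and with $\varrho$ multiplied by $1+\bar cN^{-2/3}$. Its own $\xi,\theta,\tau$, started from those of the tangent model at time $s$, differ from them by $O(N^{-2/3})$. Linearizing the equation for $H$ along $\xi$ shows that its own $H$ differs by $-N^{-2/3}(\Delta_{\mathbf c}(s,t)+o(1))$ for bounded $X$. By Lemma \ref{lem:tail}, it suffices to prove the claim without $\Delta_{\mathbf c}$, in the model's own coordinates and intrinsic time, and with $s=0$.

\smallskip
\textbf{Step 1: the deformation.} An affine model in intrinsic time is determined by $q'$ and $\theta(\cdot)$:
\[
m=\tanh\theta,\qquad\xi'=-\frac{2m}{(1-m^2)^2},\qquad\varrho=\frac2{(1-m^2)^2}-2\theta'(t)(x-\xi(t)).
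\]
Replace $\theta$ by $\theta(0)+\la(\theta-\theta(0))$. Then $\la=1$ is our model and $\la=0$ is a homogeneous ASEP. We use the open chain with $k_\pm=0$.

Fix $\varphi\in C_c^\infty(\R)$ and an antiderivative $\Phi$. Let $X_z$ be the coordinate of $z$ at time $t$ in model $\la$. Put
\[
\psi_z=N^{-1/3}\bigl(\Phi(X_{z+1})-\Phi(X_z)\bigr),\qquad F_t(h)=\exp\Bigl(\mathrm i\sum_z\psi_z\bigl(h(z)-NH_0(z/N,t)\bigr)\Bigr).
\]
There are $O(N^{2/3})$ nonzero $\psi_z$, each of size $O(1/N)$. Let $F^0$ be the analogous functional of the initial data, for another test function, and put $G_\la(t)=\E[F^0\,U_{0,t}F_t]$. This is the joint characteristic functional of $\hat h(\cdot,0)$ and $\hat h(\cdot,t)$, up to $o(1)$. Tightness and equicontinuity in $t$ hold by Lemma \ref{lem:tail}. We will show that, for every bounded function $\chi$,
\begin{equation}\label{eq:goal}
\int_0^\delta\chi(t)\,\partial_\la G_\la(t)\,dt\to0\qquad\text{uniformly in }\la .
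\end{equation}
Then $G_1(t)-G_0(t)\to0$ for every $t$.

\smallskip
\textbf{Step 2: the derivative.} Each $\cP_{z,n}$ is a signed jump operator that changes the exponent of $F_t$ by $O((n+1)^2/N)$. So the second order terms in $\cQ F_t$ add up to $O(N\cdot N^{2/3}\cdot N^{-2})$. Proposition \ref{prop:YB} gives
\[
\partial_\la G_\la(t)=\mathrm i\,\E[F^0\,U_{0,t}(F_tV_t)]+O(N^{-1/3}),
\]
where
\[
V_t=\sum_z\dot\psi_z\bigl(h(z)-NH_0(z/N,t)\bigr)+\sum_z\psi_z\bigl(\cQ h(z)-N\dot H_0(z/N,t)\bigr).
\]
Up to an exponentially small error, $\cQ h(z)$ is $N$ times the translate to $z$ of the function $j_x=\cP h(0)+\varkappa x\,\ell_0h(0)$, with $x=z/N$. Here $\cP$ is taken in infinite volume. The function $j_x$ depends only on the spins, with exponentially decaying range.

Apply \eqref{eq:carry} to $F=h(z)$ and average over Bernoulli data with parameter $\theta(0)+k$. By Lemma \ref{lem:exp}, and letting $N\to\infty$ with the model fixed, the mean of $j_x$ under spins of mean $\tanh(\theta(t)+k)$ is exactly $\dot H_k(x,t)$. Regard this mean as a function $J_x$ of the mean spin. Differentiating \eqref{eq:Hk} in $\la$, with $\tau(t)=t$ fixed, shows that
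\[
k\mapsto\dot H_k(\xi(t),t)+\dot\xi(t)\tanh(\theta(t)+k)
\]
has vanishing first and second derivatives at $k=0$. Hence $J''_{\xi(t)}(m)=0$, where $m=m(t)$. As $J_x$ is affine in $x$, we get $J_x''(m)=O(N^{-1/3})$ on the support of $\psi$. Write
\[
j_x=J_x(m)+J_x'(m)(\sigma_0-m)+\tilde\jmath_x .
\]

By \eqref{eq:Hk}, $\dot X_z=NJ'_{z/N}(m)(X_{z+1}-X_z)$. Summation by parts turns the first sum in $V_t$ into $-N^{-1/3}\sum_z\varphi(X_z)\dot X_z(\sigma_z-m)$. This cancels the linear part of the second sum, up to coefficients of size $O(N^{-2/3})$. Writing $\tilde\jmath^{\,z}$ for the translate of $\tilde\jmath_{z/N}$ to $z$, we obtain
\begin{equation}\label{eq:V}
V_t=\sum_zN\psi_z\,\tilde\jmath^{\,z}+V_t',\qquad\|V_t'\|\le CN^{-1/3}.
\end{equation}
Here and below $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$ of the Bernoulli law at the current time.

\smallskip
\textbf{Step 3: a Dirichlet form bound.} Let $\cD(f)=\sum_{|z|<L}\|f(h^z)-f(h)\|^2$, where $h^z$ is $h$ with $\sigma_z$ and $\sigma_{z+1}$ exchanged. Let $n_0=\lceil\log^2N\rceil$. At a cost $\eps_N$, we may assume that $\tilde\jmath^{\,z}$ depends on $n_0$ consecutive spins, and that its mean still vanishes to first order at $m$.

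Expand $\tilde\jmath^{\,z}$ in the orthonormal basis $\prod_{y\in I}(\sigma_y-m)/\sqrt{1-m^2}$, and let $a_k$ be the sum of the coefficients with $|I|=k$. This sum is proportional to the $k$-th derivative of the mean. So $a_0=a_1=0$ and $a_2=O(N^{-1/3})$. Also $\sum_ka_k^2/\binom{n_0}k\le C$ by the Cauchy--Schwarz inequality. Let $\Pi_n$ average over permutations of the $n\ge n_0$ consecutive spins that begin with the support of $\tilde\jmath^{\,z}$. Then
\[
\|\Pi_n\tilde\jmath^{\,z}\|^2=\sum_k\frac{a_k^2}{\binom nk}\le Cn_0^3\bigl(n^{-3}+N^{-2/3}n^{-2}\bigr).
\]

Telescope over $n=n_0,2n_0,4n_0,\dots$, up to $n\asymp N^{1/2}$. The difference $(\Pi_n-\Pi_{2n})\tilde\jmath^{\,z}$ has zero average over permutations of $2n$ spins. The spectral gap of the symmetric exclusion on these spins is at least $c/n^2$, cf.\ \cite{CLR}. Each bond lies in at most $2n$ of the $O(N^{2/3})$ blocks. So, for any function $f$ of the spins,
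\[
\Bigl|\Bigl\langle f,\sum_zN\psi_z(\Pi_n-\Pi_{2n})\tilde\jmath^{\,z}\Bigr\rangle\Bigr|\le CN^{1/3}n^{3/2}\max_z\|\Pi_n\tilde\jmath^{\,z}\|\,\cD(f)^{1/2}\le CN^{1/3}n_0^{3/2}\,\cD(f)^{1/2}.
\]
The first term $(1-\Pi_{n_0})\tilde\jmath^{\,z}$ obeys the same bound. The last terms $\Pi_n\tilde\jmath^{\,z}$ are centered and have dependence range $n$. Their weighted sum has squared norm at most $CN^{2/3}n\max_z\|\Pi_n\tilde\jmath^{\,z}\|^2\le Cn_0^3N^{-1/3}$.

Under $h\mapsto h+2$, all $F_t$ are multiplied by the same unimodular constant. If $f$ transforms in the same way, then $\bar F_tf$ is a function of the spins, and $\cD(\bar F_tf)^{1/2}\le\cD(f)^{1/2}+CN^{-2/3}\|f\|$. For such $f$ we conclude from \eqref{eq:V} that
\begin{equation}\label{eq:H-1}
|\langle f,F_tV_t\rangle|\le(\log N)^C\bigl(N^{1/3}\cD(f)^{1/2}+N^{-1/6}\|f\|\bigr).
\end{equation}

\smallskip
\textbf{Step 4: the time average.} Let $f_u=\int_u^\delta\chi(t)\,U_{u,t}(F_tV_t)\,dt$, so that $-\partial_uf_u=\cG f_u+\chi F_uV_u$ and $f_\delta=0$. The Bernoulli laws solve the forward equation, and they are invariant under $h\mapsto h^z$. Therefore
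\[
\frac d{du}\|f_u\|^2\ge cN\cD(f_u)-C|\langle f_u,F_uV_u\rangle| .
\]
Together with \eqref{eq:H-1} this gives
\[
\sup_u\|f_u\|^2\le(\log N)^C\bigl(N^{-1/3}+N^{-1/6}\sup_u\|f_u\|\bigr).
\]
So $\|f_0\|\to0$, which proves \eqref{eq:goal}.

\smallskip
\textbf{Step 5: the homogeneous end.} At $\la=0$ we replace $q'$ by $q$, using the estimate of Quastel--Sarkar \cite{QS}. The generator is the one for $q'=0$ plus $q'/(1-q')$ times a self-adjoint generator $\mathcal S$; this includes the boundary terms. The form $-\langle f,\mathcal Sf\rangle$ is at most a constant times the rate at which either dynamics, or its adjoint, dissipates $\|f\|^2$. Duhamel's formula and the Cauchy--Schwarz inequality then show that $G_0(t)$ changes by $O(|q'-q|)$. Theorem \ref{th:ACH} identifies the limit.
\end{proof}

\subsection{The colored height function}

Fix a countable dense set of times containing $0$ and $\delta$. We may enlarge the block slightly, so that these two times are interior.

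\begin{proposition}\label{prop:affine}
Jointly over $\mathbf c\in\mathbb Q^2$ and $s<t$ in this set, $\hat S^{\mathbf c}(\cdot,s;\cdot,t)$ converges in distribution, locally uniformly, to $\cL_{s,t}-\Delta_{\mathbf c}(s,t)$. The landscape $\cL$ is the same for all $\mathbf c$.
\end{proposition}

\begin{proof}
\textbf{Step 1: tightness.} Fix $\mathbf c$, $s<t$ and $M$. Let $h^\mu$ start at time $s$ from Bernoulli data $f^\mu$ of tilt $\mu$. Couple them so that $f^\mu-f^{\mu'}$ is nondecreasing for $\mu>\mu'$. Then $\hat f^\mu(X)-\hat f^0(X)\to\mu X$ in probability. By Lemma \ref{lem:var}, for $\mu>0$,
\[
\max_{X\le M}\bigl(\hat f^\mu(X)+\hat S^{\mathbf c}(X,s;Y,t)\bigr)\le\hat h^0(Y,t)+\mu M+o(1).
\]
By \eqref{eq:mean} and Lemma \ref{lem:tail}, $\hat h^\mu(Y,t)\ge\mu^2(t-s)/4-C\mu$ on $|Y|\le M$, with probability close to one when $\mu$ is large. On this event Lemma \ref{lem:var} shows that $\hat h^\mu$ is within $o(1)$ of the evolution of the following data: $f^\mu$ on $X\ge M$, continued with all spins $+1$ to the left. The difference between these data and any wedge at $X\le M$ is nondecreasing. By (P2), for $X\le M$ and $-M\le Y<Y'\le M$,
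\[
\hat S^{\mathbf c}(X,s;Y',t)-\hat S^{\mathbf c}(X,s;Y,t)\le\hat h^\mu(Y',t)-\hat h^\mu(Y,t)+o(1).
\]
Tilt $-\mu$ gives the matching lower bound. So $\hat S^{\mathbf c}$ is asymptotically equicontinuous in $Y$, uniformly in $|X|\le M$.

The time-reversed model is affine, with $\theta$ reversed in time and in sign, and it has the same coordinates. Hence (P4) gives equicontinuity in $X$, uniformly in $|Y|\le M$.

Similarly, $\max_{\pm X\ge R}(\hat f^0(X)+\hat S^{\mathbf c}(X,s;Y,t))\le\hat h^{\pm1}(Y,t)-R+o(1)$. So, with probability close to one for large $R$,
\begin{equation}\label{eq:exit}
\hat h^0(Y,t)=\max_{|X|\le R}\bigl(\hat f^0(X)+\hat S^{\mathbf c}(X,s;Y,t)\bigr)+o(1),\qquad|Y|\le M .
\end{equation}
Together with equicontinuity, this bounds $\hat S^{\mathbf c}$ from above and below. Pass to a joint subsequential limit $M^{\mathbf c}_{s,t}$ of the functions $\hat S^{\mathbf c}+\Delta_{\mathbf c}$.

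\smallskip
\textbf{Step 2: each limit is a landscape.} By \eqref{eq:exit} and Proposition \ref{prop:bern}, $(\fB,\fB\diamond M^{\mathbf c}_{s,t})$ has the law of $(\fB,\fB\diamond\cL_{s,t})$, with $\fB$ independent of $M^{\mathbf c}$.

Let $f$ be finite exactly at finitely many points $X_i\in(-R,R)$, and put $f_n(X)=\max_i(f(X_i)-n|X-X_i|)$. Condition on the event that $\fB+f_n(0)$ is within $1/n$ of $f_n$ on $[-R,R]$. It has positive probability, and it is independent of $M^{\mathbf c}$ and of the increments of $\fB$ outside $[-R,R]$. The contribution of $|X|>R$ to $(\fB+f_n(0))\diamond M^{\mathbf c}_{s,t}$ is at most $\max f_n(\pm R)\to-\infty$ plus a tight term. So $(\fB+f_n(0))\diamond M^{\mathbf c}_{s,t}\to f\diamond M^{\mathbf c}_{s,t}$ in probability. The same holds for $\cL$.

Thus $f\diamond M^{\mathbf c}_{s,t}$ and $f\diamond\cL_{s,t}$ have the same law. Independence and the triangle inequality hold before the limit. By Theorem \ref{th:DZ}, $M^{\mathbf c}$ is a directed landscape.

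\smallskip
\textbf{Step 3: the landscapes coincide.} Any two of our models lie above a third one. By (P1), it suffices to consider landscapes $\cL,\cL'$ with jointly independent increments and with $\cL'_{s,t}\le\cL_{s,t}+K(t-s)$, and to show that they are equal.

Fix $X,Y,s,t$, and a partition $s=t_0<\dots<t_n=t$ with gaps of order $1/n$. Put
\[
Z_i=(\cL'_{s,t_i}\diamond\cL_{t_i,t})(X,Y),\qquad D_i=Z_{i+1}-Z_i .
\]
Then $D_i\le C/n$. The conditional mean of $D_i$, given all blocks other than $[t_i,t_{i+1}]$, is zero, because $\cL$ and $\cL'$ have the same law on that block. So $\|D_i\|_1\le C/n$.

Let $\tilde Z_j$ be the composition defining $Z_j$ with this block omitted; note that $\tilde Z_i=\tilde Z_{i+1}$. Each $Z_j$ is a value of a directed landscape. Omitting the block shifts by $O(1/n)$ one time argument of the longer of the two remaining factors. So \eqref{eq:shape} and the H\"older bound give $\|Z_j-\tilde Z_j\|_p\le C_pn^{-1/4}$ for all $p<\infty$. By interpolation, $\|D_i\|_{p/(p-1)}\le Cn^{-7/8}$ for large $p$. Hence
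\begin{align*}
\E(Z_{i+1}-Z_0)^2-\E(Z_i-Z_0)^2&=\E\bigl[D_i\bigl(Z_{i+1}+Z_i-2\tilde Z_i-2(Z_0-\tilde Z_0)\bigr)\bigr]\\
&\le Cn^{-9/8}.
\end{align*}
Summing over $i$ and letting $n\to\infty$ gives $\cL'_{s,t}(X,Y)=\cL_{s,t}(X,Y)$ almost surely.
\end{proof}

\section{Smooth rates}\label{sec:smooth}

\subsection{Bounded potentials}

Let $v_N(X,t)$ be uniformly bounded functions that converge locally uniformly to a continuous $v$. Let \emph{model $v$} be the tangent model with both rates multiplied by $1+N^{-2/3}v_N$.

\begin{proposition}\label{prop:pot}
In distribution, locally uniformly,
\[
\hat S^v(X,0;Y,\delta)\to\cL[v](X,Y):=\sup_{\gamma(0)=X,\ \gamma(\delta)=Y}\Bigl(\|\gamma\|_\cL-\int_0^\delta\omega(t)v(\gamma(t),t)\,dt\Bigr).
\]
\end{proposition}

\begin{proof}
Let $|X|,|Y|\le M$. Take a partition $(t_i)$ of $[0,\delta]$ with gaps of order $1/n$. A \emph{chain} is a sequence $X=Z_0,Z_1,\dots,Z_n=Y$. Define
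\[
\cL^{[n]}(X,Y)=\max_{(Z_i)}\sum_i\Bigl(\cL_{t_i,t_{i+1}}(Z_i,Z_{i+1})-v(Z_i,t_i)\int_{t_i}^{t_{i+1}}\omega\Bigr).
\]
We use the following consequence of \eqref{eq:shape} and the triangle inequality.

\smallskip
$(*)$ \emph{For each $C$ there is a random $R$, independent of $n$, such that every chain or path of $\cL$-weight at least $-C$ stays in $[-R,R]$. Between any two of its points, $\cL\ge-R$ and the displacement is at most $R$ times the square root of the elapsed time.}
\smallskip

It follows that $\cL^{[n]}\to\cL[v]$ uniformly for $|X|,|Y|\le M$. For one inequality, sample a nearly optimal path at the times $t_i$. For the other, join the points of an optimal chain by geodesics. In both cases $(*)$ controls the Riemann sums.

Now fix $n$. By Lemma \ref{lem:var}, $\hat S^v(X,0;Y,\delta)$ is, up to $o(1)$, the maximum over chains of $\sum_i\hat S^v(Z_i,t_i;Z_{i+1},t_{i+1})$. For an integer $K>\sup|v_N|$, model $v$ lies between the models $(K,-K)$ and $(-K,K)$. Compare wedges in the latter with Bernoulli data of tilts $\pm1$ and $0$. By \eqref{eq:mean} and Lemma \ref{lem:tail}, up to tight terms,
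\[
\hat S^v(X,0;Z,t_i)\le-\tfrac12|Z|,\qquad\hat S^v(Z,t_i;Y,\delta)\le\tfrac14|Z|.
\]
So optimal chains are tight as $N\to\infty$. By Proposition \ref{prop:affine}, their limiting $\cL$-weight is at least $\cL_{0,\delta}(X,Y)-C$. Thus $(*)$ applies to them, as it does to the optimal chains for $\cL^{[n]}$.

Fix $\eps>0$, and a deterministic $R$ that works in $(*)$ with probability $1-\eps$. Choose $a>0$ so that, for large $n$, $v$ oscillates by less than $\eps$ on every box $\{|Z-Z^*|\le a\}\times[t_i,t_{i+1}]$ with $|Z^*|\le R$. Let $Z^*$ run over a grid of mesh $a/20$. In each box, model $v$ lies between two models $\mathbf c$ with $\bar c=v(Z^*,t_i)+O(\eps)$.

Apply Lemma \ref{lem:loc} to both comparisons in each box, with $\mu=n^{1/4}$. The total failure probability tends to zero as $N\to\infty$ and then $n\to\infty$. For large $n$, every step of the chains above lies in the central tenth of a box. Its weight in each of our models exceeds $-R-1>-\mu a/2$. By Proposition \ref{prop:affine}, the weight of the step in model $v$ is therefore
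\[
\cL_{t_i,t_{i+1}}(Z_i,Z_{i+1})-v(Z_i,t_i)\int_{t_i}^{t_{i+1}}\omega+O(\eps/n)+o(1).
\]
Summing gives $|\hat S^v-\cL^{[n]}|\le C\eps+o(1)$ with probability at least $1-2\eps$. Let $N\to\infty$, then $n\to\infty$, then $\eps\to0$.
\end{proof}

\subsection{Short times}

We return to the ASEP with the rate function $r$.

\begin{proposition}\label{prop:short}
If $\delta$ is small enough, then $\hat S(\cdot,0;\cdot,\delta)\to\cL^\kappa(\cdot,0;\cdot,\delta)$ in distribution, locally uniformly, and the limit is continuous. Moreover, for $10\le D\le c_1N^{1/3}$,
\begin{equation}\label{eq:upper}
\Prob\Bigl(\sup_{|X|,|Y|\le1}\hat S(X,0;Y,\delta)>2D^2\Bigr)\le Ce^{-cD}+\eps_N .
\end{equation}
The constants $\delta,c_1,c,C$ in \eqref{eq:upper} are uniform over characteristics with bounded $\theta$.
\end{proposition}

\begin{proof}
Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Let $\hat S^D$ correspond to the rate function $\varrho+\chi(X/D)(r-\varrho)$, where $\varrho$ is the tangent rate. This function is within a factor $1\pm CD^2N^{-2/3}$ of $\varrho$. The models for $D$ and $2D$ coincide in $|X|\le D$.

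Apply Lemma \ref{lem:loc} to these two models, in both orders, with $a=\mu=D$ and $K=CD^2$. Its hypotheses hold for $D\le c_1N^{1/3}$, once $c_1$ and $\delta$ are small. Repeat for $2D,4D,\dots$, until the scale is of order $c_1N^{1/3}$. At that scale, for $\delta$ small, (P3) shows that the truncated model gives the same values as the true one. The failure probabilities are summable. So, outside an event of probability $Ce^{-cD}+\eps_N$,
\[
\bigl|\max(\hat S,-D^2/2)-\max(\hat S^D,-D^2/2)\bigr|\le N^{-1/4}\log N,\qquad \hat S^D\le D^2,
\]
for all $|X|,|Y|\le D/10$. This proves \eqref{eq:upper}. This part did not use the normalization of time.

For fixed $D$, Taylor's formula and \eqref{eq:taukappa} show that the truncated model is a model $v$ with $\omega v=\kappa X^2\chi(X/D)$. So $\hat S^D\to\cL[v]$ by Proposition \ref{prop:pot}.

Consider a path with endpoints in $[-M,M]$ and with $\sup|\gamma|=R\ge2M$. By \eqref{eq:shape}, its length is at most $-R^2/(4\delta)+2\mathfrak C\log^2(2+2R)$. The potential, truncated or not, contributes at most $\delta R^2\sup|\kappa|$. For small $\delta$, all our suprema can therefore be restricted to paths in a random bounded interval that does not depend on $D$. Hence $\cL[v]=\cL^\kappa$ on $[-M,M]^2$ for all large $D$. Let $D\to\infty$.
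\end{proof}

\subsection{Proof of the Landscape Theorem}\label{sec:long}

Cut $[0,T]$ into blocks to which Proposition \ref{prop:short} applies, with the given times among the endpoints. The blocks are independent, so they converge jointly. Fix one of the given pairs, and let $s=t_0<\dots<t_n=t$ be the endpoints between them. The restriction of a regular characteristic to $[s,t]$ is regular.

By Lemma \ref{lem:var}, $\hat S(X,s;Y,t)$ is, up to $o(1)$, the maximum of $\sum_i\hat S(Z_i,t_i;Z_{i+1},t_{i+1})$ over chains from $X$ to $Y$. The maximum restricted to $|Z_i|\le R$ converges to the same expression for $\cL^\kappa$. That expression is continuous, and increases to $\cL^\kappa(X,s;Y,t)$ as $R\to\infty$. It remains to show that optimal chains are tight, uniformly for $|X|,|Y|\le M$. Their value is bounded below in probability. Let $z_i$ be the site with coordinate $Z_i$, and fix a small $\rho>0$.

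\smallskip
\textbf{Case 1: $|z_i/N-\xi(t_i)|>\rho$ for some $i$.} Use Lemma \ref{lem:var} to refine the chain into steps of length about $\eps$, with bounded speeds. On each step, (P3) and (P1) let us replace the rates by constant ones, within a factor $1\pm C\eps$, that lie above them. Compare the wedge with Bernoulli data whose mean spin $m$ runs over an $\eps$-net of $(-1,1)$. By Lemma \ref{lem:tail}, with probability tending to one, every step of duration $\Delta t$ and displacement $N\Delta x$ has
\[
S/N\le\min_m\bigl(m\,\Delta x-\tfrac12r(1-m^2)\Delta t\bigr)+C\eps^2 .
\]
So the sum of $S/N$ along the chain is at most $\cA(\zeta)+C\eps$, where $\zeta$ is the polygonal path through the refined chain.

Since $g$ is concave, $\cA$ is upper semicontinuous on the compact set of paths with bounded speed and bounded starting point. As $\xi$ is the unique maximizer, $\cA(\zeta)\le\cA(\xi|_{[s,t]})-c(\rho)$ for large $N$. For small $\eps$, such a chain has rescaled value at most $-cN^{2/3}$, and is not optimal.

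\smallskip
\textbf{Case 2: $|z_i/N-\xi(t_i)|\le\rho$ for all $i$.} The second variation is nondegenerate on each block. So any $x,x'$ close to $\xi(t_i),\xi(t_{i+1})$ are joined by a nearby characteristic. Its action $d_i(x,x')$ is smooth, and the centering along it is the tangent plane of $d_i$.

Apply \eqref{eq:upper} along these characteristics, for endpoints on a grid with mesh of order $N^{2/3}$, and with $2D^2=C_0+|Z_i|+|Z_{i+1}|$. The failure probabilities have a sum that is small for large $C_0$. Outside this event, for all $i$ and all $z_i,z_{i+1}$ in our range,
\[
S(z_i,t_i;z_{i+1},t_{i+1})\le Nd_i(z_i/N,z_{i+1}/N)+CN^{1/3}\bigl(C_0+|Z_i|+|Z_{i+1}|\bigr).
\]
The function $\sum_id_i(x_i,x_{i+1})$ is critical in the interior variables at $x_i=\xi(t_i)$. Its Hessian in these variables is the second variation of $\cA$ on broken Jacobi fields, and so is negative definite. For small $\rho$, the rescaled value of the chain is therefore at most
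\[
-c\sum_iZ_i^2+C\Bigl(C_0+M^2+(1+M)\sum_i|Z_i|\Bigr).
\]
Hence optimal chains are tight. This proves the convergence, and also that the limit is finite and continuous. \qed

\section{Applications}\label{sec:appl}

\begin{corollary}\label{cor:notTW}
Suppose that, along a regular characteristic, $r_{xx}$ is nonnegative and not identically zero. Then the limit law of $\hat S(0,0;0,T)$ is not an affine image of the GUE Tracy--Widom law.
\end{corollary}

\begin{proof}
Let $Z=\cL^\kappa(0,0;0,\tau(T))$ and $Z_0=\cL(0,0;0,\tau(T))$. The variable $Z_0$ is a multiple of a GUE Tracy--Widom variable. Let $\pi$ be its almost surely unique geodesic \cite{DOV}. Then
\[
Z_0-\int\kappa\pi^2\le Z\le Z_0 .
\]
At each fixed interior time $\pi\ne0$ almost surely, so $\int\kappa\pi^2>0$. Paths whose lengths tend to $Z_0$ converge uniformly to $\pi$, by $(*)$ and upper semicontinuity of the length. Hence $Z<Z_0$ almost surely.

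By Ganguly--Hegde--Zhang \cite{GHZ}, conditionally on $Z_0>u$, the path $u^{1/4}\pi$ converges to a multiple of a Brownian bridge as $u\to\infty$. So, for every $\eps>0$,
\[
(1-o(1))\,\Prob(Z_0>u+\eps)\le\Prob(Z>u)\le\Prob(Z_0>u).
\]
We have $\log\Prob(Z_0>u)=-cu^{3/2}+O(\log u)$, and the lower tail of $Z_0$ is lighter. If $Z$ had the law of $aZ_0+b$, these bounds would force $a=1$ and $b=0$. This contradicts $Z<Z_0$.
\end{proof}

\begin{example}
Let $r=r(x)$ have a strict global minimum at $0$, with $r''(0)>0$. Since $rg(\zeta'/r)\le-r/2$, the characteristic $\xi=m=0$ is regular for every $T$. Here $\tau(T)=r(0)T/2$ and $\kappa=2r''(0)/r(0)$. The current through the origin is $-S(0,0;0,T)/2$. This gives the formula in the introduction, and Corollary \ref{cor:notTW} applies.
\end{example}

\begin{example}\label{ex:second}
Let $q=0$, and take a regular characteristic with $\xi(0)=m(0)=0$. Let $n=\lfloor2aN^{2/3}\rfloor$, with $a>0$. Place first class particles on $(-\infty,-n)\cup[1,n]$ and a second class particle at $0$. Denote its position at time $T$ by $\mathfrak f$.

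The reordering argument of \cite[Proposition 6.1]{BB}, followed by (P4), applies to inhomogeneous rates. It shows that $\Prob(\mathfrak f\le z)$ is the probability that, in the packed process, at least $n+1$ of the colors in $[-n,n]$ end at positions $\le z$. That is,
\[
\Prob(\mathfrak f\le z)=\Prob\bigl(S(n,0;z,T)>S(-n-1,0;z,T)\bigr).
\]
Let $z$ have coordinate $Y$, and put $\Xi=\cL^\kappa(a,0;Y,\tau(T))-\cL^\kappa(-a,0;Y,\tau(T))$. By the Landscape Theorem, every limit point of $\Prob(\mathfrak f\le z)$ lies between $\Prob(\Xi>0)$ and $\Prob(\Xi\ge0)$.
\end{example}

\begin{remark}
We used that $r$ is smooth, that $q$ is constant, and that the characteristic is regular. Conjugate points, and discontinuous rates, are not covered by these arguments.
\end{remark}

\end{document}
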